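# Swan induction for Morava E-theory at all primes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Clausen, Mathew, Naumann and Noel conjectured an analogue of Artin's induction theorem for finite group actions on perfect modules over Morava $E$-theory. They proved it at the prime 2 and at height one. We prove it at every prime and height, and show that the conjectured family of subgroups is optimal. We extend the result to all complex orientable $L_n$-local $\mathbb E_\infty$-rings, to higher real $K$-theories and to $\mathrm{TMF}$. We then determine the chromatic height of every geometric fixed point spectrum of the equivariant algebraic $K$-theory of Morava $E$-theory.

## 1. Introduction

For an $\mathbb E_\infty$-ring $R$ and a finite group $G$, put
$$\mathrm{Rep}(G,R)=K_0\big(\mathrm{Fun}(BG,\mathrm{Perf}(R))\big).$$
Following [CMNN2], *$R$-based Swan induction holds* for a family $\mathcal F$ of subgroups of $G$ if the transfer
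$$\bigoplus_{H\in\mathcal F}\mathrm{Rep}(H,R)_{\mathbb Q}\to \mathrm{Rep}(G,R)_{\mathbb Q}$$
is surjective. For the family of cyclic subgroups, this is Artin's theorem when $R=\mathbb C$ and Swan's theorem [Sw] when $R=\mathbb Z$.

The notion is motivated by the key idea of [CMNN1]. By power operations, in the form of the May nilpotence theorem [MNN1], a rationally surjective transfer on $K_0$ forces descent after every telescopic localization.

Let $\mathcal A_p(r)$ be the class of finite abelian groups whose $p$-part has rank at most $r$ and whose prime-to-$p$ part is cyclic. It is empty for $r<0$. We use the same symbol for the resulting family of subgroups of any finite group.

### Previous results

Theorem E of [CMNN2] establishes Swan induction for:

- the abelian subgroups, if $R$ receives an $\mathbb E_1$-map from $MU$;
- the abelian subgroups of rank at most 2, if $R=KU$;
- the family $\mathcal A_2(n+1)$, if $R$ is Morava $E$-theory of height $n$ at the prime 2.

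The authors conjecture that the last statement holds at odd primes too. They also prove $T(n+1)$-local descent for the family $\mathcal A_p(0)$. That result, and its extension to $\pi$-finite $p$-groups in [BCSY], concern the top chromatic height and do not give the rational statement. To our knowledge, the conjecture was open for all odd $p$ and all $n\ge2$.

### New results

Throughout, $E$ is a Morava $E$-theory of height $n\geq1$ over a perfect field of characteristic $p$.

**Theorem A.** *For every $p$, $n$ and $G$, $E$-based Swan induction holds for $\mathcal F$ if and only if $\mathcal F\supseteq\mathcal A_p(n+1)$.*

*Equivalently, finite $G$-sets $X,Y$ have the same class in $\mathrm{Rep}(G,E)_{\mathbb Q}$ if and only if $|X^H|=|Y^H|$ for all subgroups $H\in\mathcal A_p(n+1)$.*

**Theorem B.**

1. *Let $R$ be a complex orientable $\mathbb E_\infty$-ring such that, for each prime $p$, the ring $R_{(p)}$ is $L_{n_p}$-local for some $n_p\geq 0$. Then $R$-based Swan induction holds for $\bigcup_p\mathcal A_p(n_p+1)$.*
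2. *Theorem A holds with $E$ replaced by $E^{h\Delta}$, for any finite subgroup $\Delta$ of the extended Morava stabilizer group.*
3. *The smallest family for which Swan induction holds is $\bigcup_p\mathcal A_p(2)$ for $KU$ and $KO$, and $\bigcup_p\mathcal A_p(3)$ for $\mathrm{TMF}$.*

Let $K_G(R)$ be the $\mathbb E_\infty$-algebra in genuine $G$-spectra whose $H$-fixed points are $K(\mathrm{Fun}(BH,\mathrm{Perf}(R)))$; see [CMNN2, §2]. Let $T(m)$ be a height $m$ telescope at $p$, with $T(0)=H\mathbb Q$.

**Theorem C.** *Suppose that $R$-based Swan induction holds for $\mathcal A_p(n+1)$ in every finite group. For example, $R$ may be $E$, $E^{h\Delta}$, or any complex orientable $L_n$-local $\mathbb E_\infty$-ring.*

1. *The spectrum $\Phi^HK_H(R)$ is $T(m)$-acyclic unless $H\in\mathcal A_p(n+1-m)$.*
2. *If $H\in\mathcal A_p(n+1-m)$, then $\Phi^HK_H(E)$ is not $T(m)$-acyclic.*
3. *Let $0\le m\le n+1$ and $\mathcal F=\mathcal A_p(n+1-m)$. Let $G$ act $R$-linearly on a small idempotent-complete $R$-linear stable $\infty$-category $\mathcal C$. Then*
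$$L_{T(m)}K(\mathcal C^{hG})\xrightarrow{\ \simeq\ }\lim_{G/H\in\mathcal O_{\mathcal F}(G)^{op}}L_{T(m)}K(\mathcal C^{hH}),$$
*and the assembly map $\operatorname{colim}_{\mathcal O_{\mathcal F}(G)}K(\mathcal C_{hH})\to K(\mathcal C_{hG})$ is a $T(m)$-equivalence.*

The case $m=n+1$ of (3) recovers the top-height theorem of [CMNN2] for these rings. Section 7 shows that orientability cannot be dropped from Theorem B(1).

### Method

As in [CMNN1], we play rational transfer calculations in $K_0$ against the symmetry of tensor powers. The new point is to use that symmetry already in proving the rational statement.

If Swan induction from proper subgroups fails for an abelian $p$-group $G$, certain representations of $G$ have a well-defined rational "number of fixed points". A power operation shows that this number must be an integer (§3). For $G=C_p^{4n+2}$, pushing forward along a Heisenberg extension gives a representation for which it is $1/p$. A second pushforward lowers the rank from $4n+2$ to $n+2$ (§4).

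Several ingredients have precedents. The idempotents in §3 are those of Jeff Smith [Ra, Appendix C], which are also used in [CMNN1, Appendix B] and, equivariantly, by Kuhn and Lloyd [KL]. Polynomial operations on $K_0$ go back to Dold [Do]; see also [BGMN]. The rank-lowering step is modelled on Bouc's deflation of Burnside idempotents [Bo].

## 2. Preliminaries

Let $B(G)$ be the rational Burnside ring. The marks $\phi_H(X)=|X^H|$ identify it with the ring of $\mathbb Q$-valued functions on conjugacy classes of subgroups. The table of marks is triangular, so for any family $\mathcal F$:

> $(\ast)$ An element of $B(G)$ is a linear combination of the $[G/H]$ with $H\in\mathcal F$ if and only if its marks vanish outside $\mathcal F$.

Let $e^G_H$ be the primitive idempotent supported at $H$, and write $e_G=e_G^G$. Thus $e_Gz=\phi_G(z)e_G$. We use the same symbols for images under the ring map $B(G)\to\mathrm{Rep}(G,R)_{\mathbb Q}$ given by $X\mapsto R[X]$.

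**Lemma 2.1.** *The element $e_H^G$ vanishes in $\mathrm{Rep}(G,R)_{\mathbb Q}$ if and only if $e_H$ vanishes in $\mathrm{Rep}(H,R)_{\mathbb Q}$. Swan induction holds for $\mathcal F$ if and only if this happens for all $H\notin\mathcal F$.*

*Proof.* We have $\mathrm{Res}\,e^G_H=e_H$ and $\mathrm{Ind}\,e_H=|N_GH/H|\,e^G_H$. This gives the first claim.

The image of the transfers from $\mathcal F$ is an ideal containing $e^G_H$ for $H\in\mathcal F$. By the projection formula, it is annihilated by $e^G_H$ for $H\notin\mathcal F$. The $e_H^G$ sum to 1, so the second claim follows. ∎

Let $\mathrm{Perm}(G,R)\subseteq\mathrm{Fun}(BG,\mathrm{Perf}(R))$ be the thick subcategory generated by the $R[G/H]$. It is closed under tensor products. Put
$$P(G,R)=K_0(\mathrm{Perm}(G,R))_{\mathbb Q}.$$
We say that **$R$ kills $G$** if $e_G=0$ in $P(G,R)$. This implies $e_G=0$ in $\mathrm{Rep}(G,R)_{\mathbb Q}$. If $R$ kills a quotient $G'$ of $G$, then it kills $G$, because $e_G=e_G\cdot\mathrm{Inf}(e_{G'})$.

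Parts (a) and (b) of the next lemma are essentially [CMNN2, Theorems 7.4 and 7.6]. Part (c) is the transfer argument of [CMNN1].

**Lemma 2.2.**

(a) *Let $R$ be complex orientable. Then $e^G_H=0$ in $P(G,R)$ for every nonabelian $H\le G$. Moreover, $\mathrm{Perm}(G,R)$ is generated as a thick subcategory by the $R[G/A]$ with $A$ abelian.*

(b) *If a prime $\ell$ is invertible in $R$, then $R$ kills $C_\ell^2$.*

(c) *Let $R\to R'$ be a map of $\mathbb E_\infty$-rings such that $R'$ is a perfect $R$-module and $K_0(R')_{\mathbb Q}\to K_0(R)_{\mathbb Q}$ is surjective. If $R'$ kills $G$, so does $R$.*

*Proof.* (a) Let $\mathrm{Fl}$ be the flag manifold of a faithful unitary representation of $G$ of dimension $d$. It is a finite $G$-complex with abelian isotropy groups.

By the projective bundle theorem, $R^*(\mathrm{Fl})$ has a basis of $d!$ even-degree classes that extend to $\mathrm{Fl}_{hG}$. These extensions give an equivariant equivalence between $R^{\mathrm{Fl}}$ and a sum of $d!$ even shifts of the unit. Hence $d!\cdot 1$ is a combination of the classes $[R[G/A]]$ with $A$ abelian, and $e_H^G$ annihilates these.

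The unit also lies in the thick subcategory generated by these $R[G/A]$. Applying this to each subgroup of $G$ and inducing gives the second claim.

(b) Put $G=C_\ell^2$ and $\Lambda=\mathbb Z[1/\ell]$. Comparing marks gives
$$\ell e_G=\ell[G/G]+[G/1]-\sum_{|C|=\ell}[G/C].$$
The decomposition $\Lambda[G]\cong\Lambda\times\prod_C\Lambda[\zeta_\ell]$ gives an isomorphism $\Lambda^\ell\oplus\Lambda[G]\cong\bigoplus_C\Lambda[G/C]$. The corresponding $\mathbb S[1/\ell][G]$-modules are retracts of free modules, so the isomorphism lifts to them. Now extend scalars to $R$.

(c) Restriction of scalars gives a $B(G)$-linear map $P(G,R')\to P(G,R)$ whose image contains 1. ∎

## 3. An integrality criterion

**Proposition 3.1.** *Let $R$ be a $p$-local $\mathbb E_\infty$-ring and $G$ a finite abelian $p$-group. Let $M\in\mathrm{Perm}(G,R)$ have as its underlying module a finite sum of even shifts of $R$. Suppose that $[M]\in P(G,R)$ is the image of some $z\in B(G)$ with $\phi_G(z)\notin\mathbb Z$. Then $R$ kills $G$.*

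*Proof.* Suppose the underlying module of $M$ is a sum of $d$ even shifts of $R$.

**Step 1: a $p$-integral Schur functor.** Let $\lambda$ be the partition with the $d+1$ parts $(p-1)i$, for $1\le i\le d+1$, and put $k=|\lambda|$.

Consider a box in the row of length $(p-1)i$. Write its column number as $(p-1)a-r$, with $1\le a\le i$ and $0\le r\le p-2$. Its arm has length $(p-1)(i-a)+r$ and its leg has length $i-a$. Its hook length is therefore $p(i-a)+r+1$, which is prime to $p$.

It follows that the Young symmetrizer of $\lambda$, divided by the product of the hook lengths, is an idempotent $\varepsilon\in\mathbb Z_{(p)}[\Sigma_k]$. By the hook content formula, $\varepsilon(\mathbb Z_{(p)}^{\,t})^{\otimes k}$ has rank
$$s(t)=\prod_{(i,j)\in\lambda}\frac{t+j-i}{\mathrm{hook}(i,j)}\qquad(t\in\mathbb N),$$
where rows are now numbered from the longest. **All roots of the polynomial $s$ are integers, and $s(d)=0$.**

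Realize $\varepsilon$ by a retract of the free $\mathbb S_{(p)}[\Sigma_k]$-module of rank one. Tensoring with this retract gives an exact functor $Y\mapsto\varepsilon Y$ from objects of $\mathrm{Perm}(G,R)$ with $\Sigma_k$-action to $\mathrm{Perm}(G,R)$. Put $\mathsf S(N)=\varepsilon N^{\otimes k}$.

The generators of $M$ have even degree, so $\pi_*M^{\otimes k}=\pi_*R\otimes(\mathbb Z^d)^{\otimes k}$ with the usual permutation action. Since $s(d)=0$, we get
$$\mathsf S(M)=0.\tag{1}$$

**Step 2: $[\mathsf S(N)]$ depends only on the class of $N$ in $K_0(\mathrm{Perm}(G,R))$.** A cofiber sequence $N'\to N\to N''$ gives a finite $\Sigma_k$-equivariant filtration of $N^{\otimes k}$ with associated graded $(N'\oplus N'')^{\otimes k}$. Hence $[\mathsf S(N)]=[\mathsf S(N'\oplus N'')]$.

The equivalence relation on objects generated by $N\sim N'\oplus N''$ is compatible with direct sums. The quotient monoid is already a group, since $0\sim N\oplus\Sigma N$. It is therefore $K_0$, and the claim follows.

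**Step 3: polynomiality.** For fixed $N_1,N_2$, the function $(u,v)\mapsto[\mathsf S(N_1^{\oplus u}\oplus N_2^{\oplus v})]$ on $\mathbb N^2$ is a polynomial with coefficients in $P(G,R)$.

To see this, expand the $k$th tensor power, and group the terms according to which of the $u+v$ summands occur in them. Each group is $\Sigma_k$-stable. The class of its $\varepsilon$-part depends only on the numbers $i$ and $j$ of copies of $N_1$ and $N_2$ that occur. So the function has the form $\sum_{i+j\le k}\binom ui\binom vj c_{ij}$.

**Step 4: permutation modules.** For a finite $G$-set $X$, we claim that
$$e_G[\mathsf S(R[X])]=s(|X^G|)\,e_G.\tag{2}$$
Write $X^k=\coprod_{H\le G}Z_H$, where $Z_H$ consists of the points with stabilizer $H$ in $G$. Since $G$ is abelian, $Z_H$ is a $\Sigma_k$-stable free $G/H$-set.

Thus $\varepsilon\,\mathbb S_{(p)}[Z_H]$ is a retract of a finite free $\mathbb S_{(p)}[G/H]$-module. It is free, because $\mathbb Z_{(p)}[G/H]$ is a local ring. So $\varepsilon R[Z_H]$ is a sum of copies of $R[G/H]$. For $H\ne G$, its class is annihilated by $e_G$. For $H=G$, we have $Z_G=(X^G)^k$, and the number of copies is $s(|X^G|)$. This proves (2).

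**Step 5: conclusion.** Clearing denominators and torsion, choose an integer $a>0$ and finite $G$-sets $X,Y$ such that $az=[X]-[Y]$ and
$$a[M]+[R[Y]]=[R[X]]$$
holds integrally in $K_0(\mathrm{Perm}(G,R))$.

By Step 3, there is a polynomial $F$ with $F(u,v)=e_G[\mathsf S(M^{\oplus u}\oplus R[Y]^{\oplus v})]$ on $\mathbb N^2$. Step 2 and (2) give
$$F(at,\,t+w)=s\big(t|X^G|+w|Y^G|\big)\,e_G\qquad(t,w\in\mathbb N).$$
This is therefore an identity of polynomials. Substituting $t=1/a$ and $w=-1/a$, and using (1), we obtain
$$0=e_G[\mathsf S(M)]=F(1,0)=s(\phi_G(z))\,e_G.$$
The rational number $s(\phi_G(z))$ is nonzero, since $\phi_G(z)$ is not an integer. Hence $e_G=0$. ∎

## 4. Proof of the conjecture

Fix $p$. For a complex oriented $\mathbb E_\infty$-ring $R$, let $v_i$ be the coefficient of $x^{p^i}$ in the $p$-series, so $v_0=p$. Put $I_j=(v_0,\dots,v_{j-1})$. Let $R/I_j$ be the tensor product over $R$ of the cofibers of $v_0,\dots,v_{j-1}$, with $R/I_0=R$.

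For $n\geq1$, we say that $R$ has **pure height $n$** if it is $I_n$-complete and $v_n$ acts invertibly on $R/I_n$. Such a ring is $p$-local. Morava $E$-theory is an example, as is any $K(n)$-local $\mathbb E_\infty$-algebra over it.

In 4.1–4.3, $R$ has pure height $n$. The first lemma is standard; compare [HKR, §5].

**Lemma 4.1.** *Let $A=\prod_i C_{q_i}$ be an abelian $p$-group, and let $x_i$ be the Euler class of the standard character of $C_{q_i}$. The monomials $\prod x_i^{a_i}$ with $0\le a_i<q_i^n$ form a basis of $R^*(BA)$. In particular, $R^*(BA)$ is free of rank $|A|^n$ on even-degree classes, and restriction to any subgroup of $A$ is surjective.*

*Proof.* Since $R^{B(A\times A')}=(R^{BA})^{BA'}$, it suffices to treat $A=C_q$. The monomials define a map $\bigoplus_{a<q^n}\Sigma^{-2a}R\to R^{BC_q}$ of $I_n$-complete modules. We may check that it is an equivalence after tensoring with $L=R/I_n$.

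On $\pi_*L$, the ideal $I_n$ acts nilpotently and $v_n$ acts invertibly. Modulo $I_n$, the leading term of $[q](x)$ is a power of $v_n$ times $x^{q^n}$. By Weierstrass division, $[q](x)$ acts injectively on $L^*[[x]]$, with cokernel $\bigoplus_{a<q^n}L^*x^a$. The Gysin sequence identifies this cokernel with $L^*(BC_q)$.

Restrictions are surjective because characters of subgroups extend to $A$. ∎

Let $f:\Gamma\to G$ be a surjection of finite $p$-groups with kernel $N$. Let $B_{ab}(\Gamma)\subseteq B(\Gamma)$ be spanned by the $[\Gamma/A]$ with $A$ abelian. Define a linear map
$$D:B_{ab}(\Gamma)\to B(G),\qquad D[\Gamma/A]=|A\cap N|^n\,[G/f(A)].$$

**Lemma 4.2.**

(a) *The functor $(-)^{hN}$ carries $\mathrm{Perm}(\Gamma,R)$ into $\mathrm{Perm}(G,R)$. The induced map $f_*:P(\Gamma,R)\to P(G,R)$ sends the image of $y\in B_{ab}(\Gamma)$ to the image of $Dy$.*

(b) *The number $\phi_G(Dy)$ depends only on the marks of $y$ at subgroups that map onto $G$.*

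*Proof.* (a) Let $A\le\Gamma$ be abelian. The functor $(-)^{hN}$ is right Kan extension along $B\Gamma\to BG$, and $R[\Gamma/A]$ is coinduced from $A$. Composing Kan extensions gives
$$R[\Gamma/A]^{hN}\simeq\mathrm{Coind}_{f(A)}^G\,R^{B(A\cap N)},$$
where $R^{B(A\cap N)}$ carries the residual action of $f(A)$.

By Lemma 4.1, a basis of $R^*(B(A\cap N))$ lifts to $R^*(BA)$. The lifts give an $f(A)$-equivariant equivalence between $R^{B(A\cap N)}$ and a sum of $|A\cap N|^n$ even shifts of the unit. So $R[\Gamma/A]^{hN}$ is a sum of that many even shifts of $R[G/f(A)]$. Now apply the generation statement in Lemma 2.2(a).

(b) Suppose those marks of $y$ vanish. By $(\ast)$, $y$ is a combination of the $[\Gamma/A]$ with $A$ abelian and $f(A)\neq G$. Hence $\phi_G(Dy)=0$. ∎

**Theorem 4.3.** *A ring of pure height $n$ kills $C_p^{n+2}$.*

*Proof.* **Step 1: $R$ kills $C_p^{4n+2}$.** Put
$$V=\mathbb F_p^{2n+1},\qquad Z=\mathbb F_p^2,\qquad G=\mathrm{Hom}(V,Z)\cong C_p^{4n+2}.$$
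Let $G$ act on $N=V\oplus Z$ by $g\cdot(v,z)=(v,z+g(v))$, and let $f:\Gamma=N\rtimes G\to G$ be the projection.

The subgroup $Z$ is central and $\Gamma/Z=V\times G$. Elements lying over $(v,g)$ and $(v',g')$ commute exactly when $g(v')=g'(v)$. In particular, $A_0=Z\times G$ is an abelian normal subgroup of index $p^{2n+1}$.

*Claim: every abelian subgroup $A$ with $f(A)=G$ lies in $A_0$.*

Let $U\subseteq V\times G$ be the image of $A$. It is a linear subspace projecting onto $G$. Suppose $(v,g)\in U$ with $v\ne0$. Then $g'(v)\in\operatorname{im}g$ for every $g'\in G$, so $g$ has rank 2. In particular $g\neq0$. Thus $U\to G$ is injective, and $U$ is the graph of a linear map $G\to V$. This map vanishes on all $g$ of rank one. Those span $G$, so $U=0\times G$. This proves the claim.

Let $y\in B_{ab}(\Gamma)$ have mark 1 at abelian subgroups and mark 0 at the others. By Lemma 2.2(a), $y$ maps to $1\in P(\Gamma,R)$. By Lemma 4.2(a), the object $M=R^{hN}$ lies in $\mathrm{Perm}(G,R)$, and $[M]$ is the image of $Dy$.

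By the claim, $y$ and $p^{-(2n+1)}[\Gamma/A_0]$ have the same marks at all subgroups mapping onto $G$. Since $A_0\cap N=Z$, Lemma 4.2(b) gives
$$\phi_G(Dy)=p^{-(2n+1)}\,|Z|^n=\frac1p .$$
The underlying module of $M$ is $R^{BN}$, which is a finite sum of even shifts of $R$ by Lemma 4.1. Proposition 3.1 now shows that $R$ kills $G$.

**Step 2: if $k\ge n+2$ and $R$ kills $C_p^{k+1}$, then $R$ kills $C_p^k$.** Now let $G=C_p^k$, and let $f:\Gamma=G\times C_p\to G$ be the projection. The subgroups mapping onto $G$ are $\Gamma$ and the $p^k$ graphs $K$ of homomorphisms $G\to C_p$. At these subgroups, $e_\Gamma$ has the same marks as $[\Gamma/\Gamma]-\frac1p\sum_K[\Gamma/K]$. By Lemma 4.2,
$$0=e_G\,f_*(e_\Gamma)=\phi_G(De_\Gamma)\,e_G=(p^n-p^{k-1})\,e_G .$$
The coefficient is nonzero because $k\ne n+1$. So $R$ kills $G$.

Descending induction from rank $4n+2$ finishes the proof. ∎

For optimality we need a standard finiteness fact.

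**Lemma 4.4.** *If a finite group $H$ acts on a perfect $E$-module $M$, then $M^{hH}$ is perfect.*

*Proof.* Work in $K(n)$-local $E$-modules, where homotopy orbits and homotopy fixed points agree [HoSa]. Naturally in $L$,
$$\mathrm{Hom}(M_{hH},L)\simeq(M^\vee\otimes L)^{hH}\simeq (M^\vee)_{hH}\otimes L.$$
So $M^{hH}\simeq M_{hH}$ is dualizable. Dualizable $K(n)$-local $E$-modules are perfect [Ma, Proposition 10.11]. ∎

**Proof of Theorem A.** By Lemma 2.1, we must show that $e_H=0$ in $\mathrm{Rep}(H,E)_{\mathbb Q}$ exactly when $H\notin\mathcal A_p(n+1)$. This also gives the statement about $G$-sets, because every ideal of $B(G)$ is spanned by primitive idempotents.

Suppose $H\notin\mathcal A_p(n+1)$. Then $H$ is nonabelian, or surjects onto $C_\ell^2$ for some $\ell\neq p$, or surjects onto $C_p^{n+2}$. In each case $E$ kills $H$, by Lemma 2.2 or Theorem 4.3.

Now suppose $H=H_p\times\langle c\rangle\in\mathcal A_p(n+1)$, where $H_p$ is the Sylow $p$-subgroup. Let $F$ be the fraction field of $\pi_0E$. By Lemma 4.4 and 2-periodicity, the formula
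$$\tau(M)=\mathrm{tr}\big(c\mid F\otimes_{\pi_0E}\pi_0M^{hH_p}\big)-\mathrm{tr}\big(c\mid F\otimes_{\pi_0E}\pi_1M^{hH_p}\big)$$
defines a homomorphism $\mathrm{Rep}(H,E)_{\mathbb Q}\to F$.

By Lemma 4.1, $\tau(E[H/K])$ equals $|K\cap H_p|^n$ if $c\in K$, and is zero otherwise. Checking on orbits, we find that for all $z\in B(H)$,
$$\tau(z)=\frac1{|H_p|}\sum_{g_0,\dots,g_n\in H_p}\phi_{\langle g_0,\dots,g_n,c\rangle}(z).$$
The group $H_p$ can be generated by $n+1$ elements, so $\tau(e_H)\ne0$. ∎

## 5. Proof of Theorem B

### The isotropy filtration

All Verdier quotients below are idempotent completed. For a thick subcategory $\mathcal I\subseteq\mathcal J$, the sequence
$$K_0(\mathcal I)\to K_0(\mathcal J)\to K_0(\mathcal J/\mathcal I)$$
is exact in the middle. Suppose both categories are stable under tensoring with finite $G$-sets. If the idempotent $e_G$ annihilates the two outer groups rationally, it then annihilates the middle group rationally.

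Conversely, if $R$ kills $G$, then $e_G$ annihilates $K_0(\mathcal J/\mathcal I)_{\mathbb Q}$ for all thick tensor ideals $\mathcal I\subseteq\mathcal J$ of $\mathrm{Perm}(G,R)$. Indeed, this group is a $P(G,R)$-module.

Write $\underline X$ for the Borel-complete genuine equivariant spectrum associated to a spectrum $X$ with trivial action. We use the standard isotropy separation of $\mathrm{Perm}(G,R)$; see [MNN2, §6] for background.

The category $\mathrm{Perm}(G,R)$ is the category of compact $\underline R$-modules in genuine $G$-spectra. Choose a chain of families that adds one conjugacy class $(H)$ at a time. The orbits with isotropy in these families generate a finite filtration by thick tensor ideals.

Put $W=N_GH/H$. The functor $\Phi^H$ identifies the subquotient at $H$ with the category $\mathcal Q_H(R)$ of compact $\Phi^H\underline R$-modules in $\mathrm{Fun}(BW,\mathrm{Sp})$. A finite $G$-set $X$ acts on it by tensoring with the $W$-set $X^H$. Thus
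$$R\text{ kills }G\iff e_G\,K_0(\mathcal Q_H(R))_{\mathbb Q}=0\ \text{ for all }H\le G.\tag3$$

We need two elementary facts:

(i) If $|H|$ is divisible by two distinct primes, then $\Phi^H\underline X=0$.

(ii) If $H\neq1$ is a $p$-group and $p$ acts invertibly on $X$, then $\Phi^H\underline X=0$.

In each case there is a virtual $H$-set with no fixed points whose cardinality acts invertibly on $X$. In (i), take an integer combination of Sylow coset spaces with cardinality 1. In (ii), take $H/1$. This virtual $H$-set acts invertibly on the Borel spectrum $\underline X$ and by zero on $\Phi^H\underline X$, which proves both facts.

By (ii), for a nontrivial $p$-group $H$, the ring $\Phi^H\underline R$ is unchanged when primes other than $p$ are inverted in $R$.

**Lemma 5.1.** *Let $p\ne q$ be primes. If $R[1/p]$ and $R[1/q]$ kill $G$, so does $R$.*

*Proof.* We check (3). For $H\ne1$, facts (i) and (ii) show that $\mathcal Q_H(R)$ is zero, or is equivalent by base change to $\mathcal Q_H(R[1/p])$ or $\mathcal Q_H(R[1/q])$.

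For $H=1$ we have $\mathcal Q_1(R)=\mathrm{Perf}(R[G])$. Its thick ideal generated by $(R/p)[G]$ is unchanged on inverting $q$, and the quotient is $\mathcal Q_1(R[1/p])$. ∎

### The height filtration

**Lemma 5.2.** *Let $S$ be a complex oriented $\mathbb E_\infty$-ring and let $t\ge0$. Suppose $S\otimes F=0$ for a finite $p$-local spectrum $F$ of type $t+1$. Let $Q=C_p^{t+2}$. Then $e_Q$ annihilates $K_0(\mathrm{Perf}(S[Q]))_{\mathbb Q}$.*

*Proof.* We first show that $S/I_{t+1}=0$. Consider the $p$-local ring spectrum $\mathrm{End}_S(S/I_{t+1})$. For $j\le t$ it is $K(j)$-acyclic, because $I_{t+1}$ acts nilpotently on it and generates the unit ideal in $K(j)_*S$. For $t<j\le\infty$ it is $K(j)$-acyclic because $S$ is. It therefore vanishes by the nilpotence theorem [HS].

Let $\mathcal C_j\subseteq\mathrm{Perf}(S[Q])$ be the thick subcategory generated by $(S/I_j)[Q]$. We obtain a filtration
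$$\mathrm{Perf}(S[Q])=\mathcal C_0\supseteq\mathcal C_1\supseteq\dots\supseteq\mathcal C_{t+1}=0,$$
whose terms are stable under tensoring with finite $Q$-sets. Passing to $\mathcal C_j/\mathcal C_{j+1}$ inverts $v_j$ on mapping spectra.

Put $S_j=S[v_j^{-1}]^\wedge_{I_j}$, an $\mathbb E_\infty$-algebra over $S$. We have $S[v_j^{-1}]/I_j\simeq S_j/I_j$. So base change identifies $\mathcal C_j/\mathcal C_{j+1}$ with the thick subcategory of $\mathrm{Perm}(Q,S_j)$ generated by $(S_j/I_j)[Q]$. This subcategory is a tensor ideal.

It remains to see that $S_j$ kills $Q$ for $0\le j\le t$. For $S_0=S[1/p]$, this follows from Lemma 2.2(b). For $j\ge1$, the ring $S_j$ has pure height $j$ and $Q$ surjects onto $C_p^{j+2}$, so Theorem 4.3 applies. ∎

**Proposition 5.3.** *If $R$ is complex orientable and $R_{(p)}$ is $L_n$-local, with $n\geq0$, then $R$ kills $G=C_p^{n+2}$.*

*Proof.* Let $H\le G$ have rank $r$. Write $G=H\times Q$ and $S=\Phi^H\underline R$. The ring $S$ is an $R$-algebra, so it is complex orientable. The residual $Q$-action on $S$ is trivial, because it is obtained functorially from the trivial $Q$-action on $R$. Hence $\mathcal Q_H(R)=\mathrm{Perf}(S[Q])$, and $e_G$ acts on its rational $K_0$ as $e_Q$.

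The blueshift theorem [BHN+, Theorem 1.5] says that $\Phi^H\underline{L_n^f\mathbb S}\otimes F=0$ for every finite $p$-local $F$ of type at least $\max(n+1-r,0)$. For $H\neq1$, the ring $S\simeq\Phi^H\underline{R_{(p)}}$ is an algebra over $\Phi^H\underline{L_n^f\mathbb S}$, so $S\otimes F=0$ for these $F$. For $H=1$, the same conclusion holds by hypothesis.

If $r\geq n+1$, then $S=0$. Otherwise Lemma 5.2 applies with $t=n-r$, since $Q$ has rank $t+2$. Now use (3). ∎

**Proof of Theorem B.** (1) Let $H\notin\bigcup_p\mathcal A_p(n_p+1)$. We show that $R$ kills $H$.

If $H$ is nonabelian, use Lemma 2.2(a). If $H$ surjects onto some $C_p^{n_p+2}$, use Proposition 5.3. Otherwise $H$ is abelian and has noncyclic Sylow subgroups at two distinct primes $p$ and $q$. Then $R[1/p]$ and $R[1/q]$ kill $H$ by Lemma 2.2(b), and Lemma 5.1 applies.

(2) and (3). By [CMNN1, §5 and Appendix B], the hypotheses of Lemma 2.2(c) hold for the Galois extensions
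$$E^{h\Delta}\to E,\qquad KO\to KU,\qquad \mathrm{TMF}[1/3]\to\mathrm{TMF}(3),\qquad\mathrm{TMF}[1/2]\to\mathrm{TMF}(4).$$
The targets are complex orientable. At every prime, $KU$ is $L_1$-local, and $\mathrm{TMF}(3)$ and $\mathrm{TMF}(4)$ are $L_2$-local.

By the proofs of Theorem A and part (1), each target kills all groups outside the asserted class. By Lemma 2.2(c), so does each source. Lemma 5.1 then gives the same for $\mathrm{TMF}$.

For optimality, note that $E^{h\Delta}$ maps to $E$. At every prime, $KO$ and $KU$ map to a Morava $E$-theory of height 1, and $\mathrm{TMF}$ maps to one of height 2. So the remaining idempotents $e_H$ are nonzero by Theorem A. ∎

## 6. Proof of Theorem C

We now pass from rational to telescopic statements by the method of [CMNN1]. For $H=1$, part (1) is an instance of [CMNN2, Theorem G].

Write $\Psi_H=\Phi^HK_H(R)$. The ring map $\mathrm{Rep}(H,R)_{\mathbb Q}\to(\pi_0\Psi_H)_{\mathbb Q}$ annihilates transfers from proper subgroups, so it sends $e_H$ to 1. By hypothesis and Lemma 2.1,
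$$\Psi_H\otimes\mathbb Q\neq0\ \Longrightarrow\ H\in\mathcal A_p(n+1).\tag4$$

For any finite group $A$, consider the genuine $A$-equivariant ring $\Phi^HK_{H\times A}(R)$. Its underlying ring with $A$-action is obtained by applying the functor $\Phi^HK_H(-)$ to $R$ with its trivial $A$-action. It is therefore $\Psi_H$ with trivial action. Borel completion gives a ring map
$$\Psi_{H\times A}\to\Phi^A\underline{\Psi_H}.\tag5$$

**Proof of (1).** The case $m=0$ is (4). Let $m\ge1$, and suppose $\Psi_H$ is not $T(m)$-acyclic. Being a ring spectrum, it is then not $K(m)$-acyclic [LMMT, Lemma 2.3].

Let $E'$ be a Morava $E$-theory of height $m$, and put $S=L_{K(m)}(\Psi_H\otimes E')\neq0$. The May nilpotence theorem [MNN1] implies that a rationally trivial $\mathbb E_\infty$-ring is $K(m)$-acyclic. Hence $S\otimes\mathbb Q\ne0$.

Take $A=C_p^m$. The ring $\Phi^A\underline S$ is obtained from $S^{BA}$ by inverting the Euler classes of the nontrivial characters. By Lemma 4.1,
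$$\pi_*\Phi^A\underline S\cong\pi_*S\otimes_{\pi_0E'}\pi_0\Phi^A\underline{E'}.$$
The ring $\pi_0\Phi^A\underline{E'}$ is faithfully flat over $\pi_0E'[1/p]$ [HKR, Proposition 6.5]. So $\Phi^A\underline S$ is rationally nonzero.

By (5), $\Psi_{H\times A}$ is rationally nonzero as well. By (4), $H\times C_p^m\in\mathcal A_p(n+1)$, which means that $H\in\mathcal A_p(n+1-m)$.

**Proof of (2).** Let $R=E$. Write $H=H_p\times C$, where $H_p$ has rank $r\le n+1-m$ and $C$ is cyclic of order prime to $p$. Since nonacyclicity passes from the target of a ring map to its source, we may assume that the residue field of $E$ is algebraically closed.

Then $\mathrm{Fun}(BC,\mathrm{Perf}(E))$ splits according to the characters of $C$. Its $K$-groups are $K_*(E)\otimes R_{\mathbb C}(C)$, where $R_{\mathbb C}(C)$ is the complex representation ring. After $p$-localization, $\Psi_C$ is the summand cut out by $e_C$. This is a free $K(E)_{(p)}$-module of rank $|(\mathbb Z/|C|)^\times|$.

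Yuan [Yu] proved that $L_{T(n+1)}K(E)\neq0$, so $L_{T(n+1)}\Psi_C\neq0$. By the chromatic Nullstellensatz [BSY], there is an $\mathbb E_\infty$-map from $\Psi_C$ to a Morava $E$-theory $E''$ of height $n+1$. Then (5) gives a ring map $\Psi_H\to\Phi^{H_p}\underline{E''}$.

The target is not $K(n+1-r)$-acyclic [BHN+, §3]. By Hahn's theorem [Ha], a $K(m)$-acyclic $\mathbb E_\infty$-ring is acyclic at all larger finite heights. So the target is not $K(m)$-acyclic, and hence $\Psi_H$ is not $T(m)$-acyclic.

**Proof of (3).** Choose a finite $p$-local $\mathbb E_1$-ring $V$ of type $m$, and put $T=L^f_mV$. Then $T$ is Bousfield equivalent to $T(m)$, and $V\otimes L_{T(m)}X\simeq T\otimes X$ naturally in $X$.

By (1), all geometric fixed points of $\widetilde E\mathcal F\otimes T\otimes K_G(R)$ vanish, so this $G$-spectrum is zero. For every $K_G(R)$-module $\mathbf M$, it follows that
$$\widetilde E\mathcal F\otimes T\otimes\mathbf M=0\qquad\text{and}\qquad F(\widetilde E\mathcal F,\,T\otimes \mathbf M)=0.$$
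Taking $G$-fixed points gives
$$\operatorname*{colim}_{\mathcal O_{\mathcal F}(G)}T\otimes\mathbf M^H\ \simeq\ T\otimes\mathbf M^G\ \simeq\ \lim_{\mathcal O_{\mathcal F}(G)^{op}}T\otimes\mathbf M^H.$$
Tensoring with $V$ preserves limits and detects equivalences between $T(m)$-local spectra. So the second equivalence also holds with $L_{T(m)}$ in place of $T\otimes-$.

Finally, both $H\mapsto K(\mathcal C^{hH})$ and $H\mapsto K(\mathcal C_{hH})$ are the fixed points of $K_G(R)$-modules [CMNN2, §2]. ∎

## 7. Orientability cannot be dropped

**Proposition 7.1.** *Let $p$ be odd, let $R=L_{K(1)}\mathbb S$, and let $G=C_p\rtimes\langle h\rangle$ be dihedral of order $2p$. Then $R$-based Swan induction fails for the family of proper subgroups of $G$. In particular, it fails for the abelian subgroups.*

*Proof.* For $M\in\mathrm{Fun}(BG,\mathrm{Perf}(R))$, put $V_i(M)=\pi_i(KU_p\otimes_RM)^{tC_p}$. By Lemma 4.4, this is a finite-dimensional vector space over $\pi_0KU_p^{tC_p}=\mathbb Q_p(\zeta_p)$.

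Let $\gamma=p-1$. Both $h$ and the Adams operation $\psi^\gamma$ invert $\zeta_p$. Hence $\theta=h\psi^\gamma$ acts linearly on $V_i(M)$.

For a finite-dimensional vector space $V$ with an automorphism $\theta$, let $w(V)$ be the number of eigenvalues in $\gamma^{\mathbb Z}$ minus the number in $-\gamma^{\mathbb Z}$, counted with multiplicity. These two sets are disjoint. The function $w$ is additive in exact sequences. It is also unchanged by Bott periodicity, which multiplies $\theta$ by $\gamma$. So $M\mapsto w(V_0(M))-w(V_1(M))$ defines a homomorphism $\mathrm{Rep}(G,R)\to\mathbb Z$.

For $M=R[X]$, we have $V_1=0$ and $V_0=\mathbb Q_p(\zeta_p)[X^{C_p}]$, with $\theta$ acting by the involution $h$. The homomorphism therefore sends $R[X]$ to $|X^G|$. It sends $e_G$ to 1, and Lemma 2.1 concludes the proof. ∎
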